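\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\DEF}[1]{{\em #1\/}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Minimum degree $(5/3+o(1))t$ forces a strong immersion of $K_t$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A strong immersion of the complete graph $K_t$ in a graph $G$ consists of $t$
vertices of $G$ joined in pairs by edge-disjoint paths, none of which passes
through any of the $t$ vertices. We prove that every simple graph of minimum
degree at least $(5/3+o(1))t$ contains a strong immersion of $K_t$. The best
published bounds are $11t+7$ for strong immersions and $7t+7$ for ordinary
ones. No constant smaller than $2$ is possible if minimum degree is replaced by
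average degree. The proof reduces the problem to dense graphs, where it is
treated as a multicommodity flow problem.
\end{abstract}

\section{Overview}

All graphs in this paper are finite, and they are simple unless we say
otherwise. An \DEF{immersion} of a graph $H$ in a graph $G$ represents the
vertices of $H$ by distinct vertices of $G$, called \DEF{branch vertices}, and
the edges of $H$ by edge-disjoint paths between the corresponding branch
vertices. It is \DEF{strong} if no branch vertex is an internal vertex of any
of these paths. Both containment relations are transitive.

Lescure and Meyniel \cite{LM} and Abu-Khzam and Langston \cite{AL} proposed an
immersion analogue of Hadwiger's conjecture: every graph of chromatic number
$t$ should contain an immersion of $K_t$. Such a graph has a subgraph of
minimum degree at least $t-1$, which leads to the following question from
\cite{DKMO}.

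\begin{problem}\label{prb}
Determine the least integer $f(t)$ such that minimum degree at least $f(t)$
forces an immersion of $K_t$.
\end{problem}

The trivial bound $f(t)\ge t-1$ is attained for $t\le7$ \cite{DKMO,LM}, but not
for $t\ge 8$ \cite{CH}. DeVos, Dvo\v{r}\'ak, Fox, McDonald, Mohar and Scheide
\cite{DDFMMS} gave the first linear upper bound by showing that minimum degree
$200t$ forces a strong immersion of $K_t$. Dvo\v{r}\'ak and Yepremyan \cite{DY}
lowered this to $11t+7$ and asked whether $f(t)\le t$. Gauthier, Le and Wollan
\cite{GLW} proved that $f(t)\le 7t+7$, using immersions that need not be
strong. For graphs that exclude a fixed complete bipartite subgraph, Liu, Wang
and Yang \cite{LWY} showed that degree $(1+o(1))t$ suffices. Our main result is
as follows.

\begin{theorem}\label{main}
For every $\eps_0>0$ and all sufficiently large $t$, every graph with minimum
degree at least $(5/3+\eps_0)t$ contains a strong immersion of $K_t$.
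\end{theorem}

The value $2t$ is a natural barrier here. The graph $K_{t-2,n}$ has no
immersion of $K_t$, and its average degree tends to $2t-4$ as $n$ grows. So
Theorem~\ref{main} shows that the minimum degree problem and the average degree
problem have different leading constants. Greedy colouring gives the following
consequence.

\begin{corollary}
Every graph with no strong immersion of $K_t$ has list chromatic number at most
$(5/3+o(1))t$.
\end{corollary}

We do not determine the optimal constant in Problem~\ref{prb}, and we have no
reason to think that it is $5/3$.

The proofs in \cite{DDFMMS,DY,GLW} split off vertices one after another. Our
proof works with edge-cuts and flows instead. Section~\ref{sect:prelim}
collects the tools. In Section~\ref{sect:proof} we derive Theorem~\ref{main}
from two lemmas. The first treats dense graphs and is proved in
Section~\ref{sect:dense}. The second reduces the problem to dense graphs and is
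proved in Section~\ref{sect:red}.

\section{Preliminary results}\label{sect:prelim}

Throughout, $d$ is a large integer, and asymptotic notation refers to
$d\to\infty$ with all constants fixed. The constants implicit in $O(\eps)$ are
absolute. \emph{We measure vertex sets in units of $d$ and edge sets in units
of $d^2$.} Thus $\|Y\|=|Y|/d$, and $\deg_Y(v)$ is the number of neighbours of
$v$ in $Y$ divided by $d$. The numbers of edges inside $Y$, between $Y$ and
$Z$, and leaving $Y$, each divided by $d^2$, are denoted by $e(Y)$, $e(Y,Z)$
and $\partial(Y)$. A subscript on $\partial$ specifies the graph or edge set.
For a function $x$ on vertices we put $x(Y)=\frac1d\sum_{v\in Y}x(v)$;
probability distributions are not rescaled. We will often use the inequality
\begin{equation}\label{posi}
 \partial(Y)+\partial(Z)\ge\partial(Y\sm Z)+\partial(Z\sm Y).
\end{equation}
If all vertices of $Y$ have degree at least $d$, then
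$\partial(Y)\ge\|Y\|(1-\|Y\|)$.

We quote two results on immersions.

\begin{lemma}[{\cite[Section 2]{DY}}]\label{nearreg}
If a graph of minimum degree at least $k$ has no strong immersion of $K_t$,
then it contains a strong immersion of a graph with minimum degree at least
$k-1$ and maximum degree at most $k+t$.
\end{lemma}

\begin{theorem}[\cite{DDFMMS}]\label{oneimm}
A graph with $N$ vertices and $2cN^2$ edges contains a strong immersion of a
complete graph on at least $c^2N$ vertices in which every path has two edges.
\end{theorem}

The next lemma is a standard greedy argument, compare \cite[Lemma 2.1]{FW}.

\begin{lemma}\label{clean}
Let $s$ be a positive integer. A graph with $N>4s$ vertices and at most $s^2$
nonadjacent pairs contains a strong immersion of $K_{N-4s}$.
\end{lemma}

\begin{proof}
Delete the at most $2s$ vertices with more than $s$ non-neighbours, and set
aside $2s$ further vertices. Join the nonadjacent pairs of remaining vertices
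one at a time by paths of length two through the vertices set aside. Each end
of the current pair rules out at most $s-1$ choices.
\end{proof}

A \DEF{rooted graph} $G$ consists of a simple graph on a set $V_0$ and a
further vertex $r$, the \DEF{root}, at which parallel edges are allowed. We
require every vertex of $V_0$ to have degree between $d$ and $2d$ in $G$.

Let $W\subseteq V_0$ and $0<p<1$. We think of each vertex of $W$ as a branch
vertex with probability $p$. Put $q(s)=1-p$ for $s\in W$, and $q(s)=1$ for all
other vertices. A \DEF{$(W,p)$-routing} is a family of walks with nonnegative
weights, each joining two nonadjacent vertices of $W$, such that:
\begin{itemize}
\item each nonadjacent pair in $W$ receives total weight at most $p^2$, and the
shortfalls sum to $o(d^2)$;
\item each edge $us$ with $u\in W$ has load at most $p\,q(s)$ as an end edge of
walks with end $u$;
\item each edge $ss'$ has load at most $q(s)q(s')$ as an inner edge of walks.
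\end{itemize}
Loads are counted with multiplicity. Routings can be rounded by the method of
Haxell and R\"odl \cite{HR}.

\begin{lemma}\label{round}
Fix $\eps,c,K_0>0$. Suppose that a rooted graph with $\|V_0\|\le K_0$ has a
$(W,p)$-routing with $c\le p\le1-c$. Then there are a set $T\subseteq W$ with
$\|T\|\ge p\|W\|-\eps$ and edge-disjoint paths, internally disjoint from $T$,
that join all but $O(\eps)d^2$ pairs of vertices of $T$.
\end{lemma}

\begin{proof}
We use Kahn's theorem \cite[Theorem 1.2]{Kahn}: if a hypergraph with edges of
bounded size has a fractional matching of total weight $\nu$ in which any two
vertices lie together in edges of total weight $o(1)$, then it has a matching
of size $(1-o(1))\nu$.

Replace $r$ by a set $R$ of $2d$ vertices, and redirect the edges between $r$
and each $v\in V_0$ to distinct random vertices of $R$. By Hoeffding's
inequality we may assume that $e(Y,R')=e(Y,\{r\})|R'|/|R|+o(1)$ for all
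$Y\subseteq V_0$ and $R'\subseteq R$. Take a sufficiently regular Szemer\'edi
partition refining $\{W,V_0\sm W,R\}$, and let $T$ consist of a $p$-fraction of
every part inside $W$. The set $T$ splits the parts into \DEF{cells}.

Map each walk to a cyclic sequence of cells. Its ends go to the cells inside
$T$ of their parts, and its internal vertices go to the cells outside $T$.
Visits to $r$ are distributed over the cells in $R$ in proportion to their
sizes. Consecutive cells are regarded as joined by their edges, except that the
two end cells are joined by their nonedges. Discard the sequences that are
longer than a large constant, meet the exceptional part, or use a pair that is
irregular, has very small density, or lies within one part. This loses weight
$O(\eps)d^2$. By regularity and the definition of a routing, every remaining
pair of cells has load at most $1+\eps'$ times its number of edges (or
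nonedges), where $\eps'$ is as small as we wish.

Spread the weight of each sequence evenly over all cycles that follow it. By
the counting lemma, almost every edge or nonedge in a given position lies in
nearly the average number of these cycles. Delete the cycles that use the
exceptions, and scale down slightly. After a further loss of $O(\eps)d^2$ we
have a fractional packing of cycles, each consisting of a nonedge of $T$ and a
path internally disjoint from $T$. A cycle of length $k$ has weight
$O(d^{2-k})$, and two distinct pairs of vertices lie in $O(d^{k-3})$ such
cycles. So Kahn's theorem gives paths for all but $O(\eps)d^2$ nonedges of $T$.
Adjacent pairs use their own edges. Finally, identify $R$ to $r$ and shorten
the resulting trails to paths.
\end{proof}

For graphs of unbounded order we need a way to divide all edge-cuts evenly. The
following proof combines a resistance bound of the type given by Benjamini and
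Kozma \cite{BK} with repeated halving, as in \cite{HO}.

\begin{lemma}\label{split}
Fix $0<c\le1$. Let $H$ have maximum degree at most $2d$, and suppose that
$\partial_H(Y)\ge c\min\{\|Y\|,\|Y\|^{2/3}\}$ whenever $|Y|\le|V(H)|/2$. Let
$k$ be a power of two.
\begin{enumerate}
\item[\rm(a)] If $k$ is fixed, then every $F\subseteq E(H)$ has a partition
$F_1,\dots,F_k$ such that
$|\partial_{F_i}(Y)-\partial_F(Y)/k|\le o(1)\,\partial_H(Y)$ for all $i$ and
$Y$.
\item[\rm(b)] If $k\le c'd$, where $c'>0$ depends only on $c$, then $E(H)$ has
a partition into $k$ parts, each containing a fraction between $1/(2k)$ and
$2/k$ of every edge-cut.
\end{enumerate}
\end{lemma}

\begin{proof}
Send a unit electrical current from $u$ to $v$, and order the vertices by
decreasing potential, with $u$ first and $v$ last. For $i\le|V(H)|/2$, at least
$b_i=c\min\{di,d^{4/3}i^{2/3}\}$ edges leave the first $i$ vertices. At least
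$b_i/2$ of them carry current at most $2/b_i$, and these reach at least
$b_i/(4d)$ vertices. So the potential drops by at most $2/b_i$ over the next
$\lceil b_i/(4d)\rceil$ positions, and by $O(di/b_i^2)$ while $i$ doubles. Sum
over the powers of two, and argue in the same way from $v$. This shows that all
effective resistances are at most some $\rho=O(1/d)$.

Kyng, Luh and Song \cite{KLS}, extending \cite{MSS}, proved that for any
vectors $u_i$ there are signs such that
$\|\sum\pm u_iu_i^*\|_{\rm op}\le4\|\sum(u_iu_i^*)^2\|_{\rm op}^{1/2}$. Let
$L_H$ be the Laplacian of $H$. Apply this result to the signed incidence
vectors of the edges of $F$, multiplied by $L_H^{-1/2}$. Their squared norms
are the effective resistances, so we obtain a partition $F=F'\cup F''$ with
$\pm(L_{F'}-L_{F''})\preceq4\sqrt\rho\,L_H$. Iterating proves (a).

For (b), halve each part relative to its own Laplacian. As long as the parts
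after $j$ steps have Laplacians between $2^{-j-1}L_H$ and $2^{-j+1}L_H$, the
next step has relative error at most $4\sqrt{2^{j+1}\rho}$. These errors sum to
$O(\sqrt{k\rho})$, so the bounds persist if $c'$ is small.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sect:proof}

Let $d$ be the minimum degree. We look for about $3d/5$ branch vertices, and
hence for about $0.18d^2$ paths. Suppose that the neighbourhoods of any two
branch vertices are joined by a flow of somewhat larger value. We can then give
every pair an equal share of every edge and route the pairs independently. We
will find a set in which the relevant cuts have size about $\theta d^2$ or
more, where
\[ \theta=2/9. \]
Call a set $Y$ a \DEF{cluster} if $\|Y\|\ge1/3$ and $\partial(Y)<\theta$. In a
rooted graph we also require that $r\notin Y$. Since
$\partial(Y)\ge\|Y\|(1-\|Y\|)$, every cluster satisfies $\|Y\|>2/3$. Thus,
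however a cluster is split in two, one of the pieces has size at least $1/3$.
This allows us to uncross cuts, and it is the reason for our choice of
$\theta$.

\begin{lemma}\label{dense}
Fix $K_0$. Let $G$ be a rooted graph with $\|V_0\|\le K_0$, and suppose that
\begin{equation}\label{big}
 \text{$V_0$ is a cluster\quad or\quad}\|V_0\|\ge12+3\partial(V_0).
\end{equation}
Then $G$ has a $(W,p)$-routing with $p\le0.99$ and $p\|W\|=3/5+o(1)$.
\end{lemma}

The second lemma says that all but $O(d)$ vertices can be treated as a single
root.

\begin{lemma}\label{reduce}
For every $\eps>0$ there is $K_0$ such that, for large $d$, every graph $G$
with all degrees between $d$ and $2d$ contains one of the following.
\begin{enumerate}
\item[\rm(i)] A set $T$ of $\lfloor3d/5\rfloor$ vertices and edge-disjoint
paths, internally disjoint from $T$, that join all but $O(\eps)d^2$ pairs of
vertices of $T$.
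\item[\rm(ii)] A set $V_0$ with $\|V_0\|\le K_0$ that satisfies \eqref{big} and
has the following property. Given any disjoint pairs of edges leaving $V_0$,
there are edge-disjoint paths in $G-V_0$ that join the outer ends of all but
$O(\eps)d^2$ of these pairs.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Let $d=\lceil(5/3+\eps_0)t\rceil-1$, and let $\eps$ be small in terms of
$\eps_0$. By Lemma~\ref{nearreg} we may assume that all degrees of our graph
$G$ lie between $d$ and $2d$. Apply Lemma~\ref{reduce}. In case (ii), identify
$V(G)\sm V_0$ to a root (adding an isolated root if $V_0=V(G)$), and apply
Lemmas~\ref{dense} and~\ref{round}. The resulting paths pass through the root
along disjoint pairs of edges, so all but $O(\eps)d^2$ of them extend to
edge-disjoint paths of $G$.

In either case, $G$ contains a strong immersion of a graph with
$(3/5-O(\eps))d$ vertices and $O(\eps)d^2$ nonadjacent pairs. By
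Lemma~\ref{clean}, it contains a strong immersion of a complete graph on
$(3/5-O(\sqrt\eps))d\ge t$ vertices.
\end{proof}

\section{Routings in dense graphs}\label{sect:dense}

In this section we prove Lemma~\ref{dense}. Let $G$ be as in that lemma, let
$V=V_0\cup\{r\}$, and put $\varphi(y)=\min\{2y/3,\theta\}$. Every
$Y\subseteq V_0$ that is not a cluster satisfies
$\partial(Y)\ge\varphi(\|Y\|)$. Until the last proof of the section we assume
that $G$ has a cluster.

We begin with an uncrossing argument in the spirit of Gomory and Hu \cite{GH}.
A set $B\subseteq V$ \DEF{holds} the root if $r\in B$, and it \DEF{holds} a
cluster $C$ if $\|B\cap C\|\ge1/3$. An \DEF{anchor} for a cluster $U$ is either
the root or a cluster disjoint from $U$, such that every $B\subseteq V\sm U$
holding it has $\partial(B)\ge\partial(U)$. For any $B\subseteq V$, either $B$
or its complement holds the anchor. Hence \eqref{posi} gives
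\begin{equation}\label{uncross}
 \partial(B)\ge\partial(U\sm B)\ \text{ if $B$ holds the anchor},\qquad
 \partial(B)\ge\partial(U\cap B)\ \text{ otherwise}.
\end{equation}
The root is an anchor for any cluster minimizing $\partial$. So we may fix an
inclusion-minimal cluster $U$ that has an anchor. If this anchor is a cluster
$C$, we may assume that $\partial(C')\ge\partial(C)$ for every cluster
$C'\subseteq C$, since every such $C'$ is also an anchor.

\begin{lemma}\label{leaf}
Every $Y\subseteq U$ with $\|Y\|\ge1/3$ has $\partial(Y)\ge\partial(U)$, and
$U$ does not contain two disjoint clusters.
\end{lemma}

\begin{proof}
If $Y\subseteq U$ is a cluster minimizing $\partial$, then by \eqref{uncross}
the anchor of $U$ is an anchor for $Y$. So $Y=U$, which proves the first
statement.

Suppose that $Y_1,Y_2\subseteq U$ are disjoint clusters. Choose them with
$\partial(Y_1)+\partial(Y_2)$ minimum and $\partial(Y_1)\le\partial(Y_2)$. We
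obtain a contradiction by showing that $Y_2$ is an anchor for $Y_1$. Let
$B\subseteq V\sm Y_1$ hold $Y_2$. If $B$ does not hold the anchor of $U$, then
$\partial(B)\ge\partial(U\cap B)\ge\partial(Y_2)$ by our choice. Otherwise
$\partial(B)\ge\partial(U\sm B)$, and
\[
 \partial(U\sm B)+\partial(Y_2)\ge\partial\bigl(U\sm(B\cup Y_2)\bigr)
 +\partial(Y_2\cap B)\ge\partial(Y_1)+\partial(Y_2)
\]
by \eqref{posi} and our choice. In both cases $\partial(B)\ge\partial(Y_1)$.
\end{proof}

Now fix a cluster $X\subseteq U$ that minimizes $\partial(X)+0.3\|X\|$, and put
$\gamma=\partial(X)$ and $n=\|X\|$. The branch vertices will lie in $X$.

\begin{lemma}\label{profile}
The set $X$ has the following properties.
\begin{enumerate}
\item[\rm(a)] Every $Y\subseteq X$ with $\|Y\|\ge1/3$ has
$\partial(Y)\ge\gamma$.
\item[\rm(b)] Every $v\in X$ has $\deg_X(v)\ge1/2$. If $\gamma\le0.15$, then
$\deg_X(v)\ge0.65$.
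\item[\rm(c)] Let $B\subseteq V$ and $y=\min\{\|X\cap B\|,\|X\sm B\|\}$. Then
$\partial(B)\ge0.2\min\{1,y/0.65\}$. If $\gamma>0.15$, then
$\partial(B)\ge\theta\min\{1,2y\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the choice of $X$. Applied to $X\sm\{v\}$, it shows that
at least half of the edges at $v$ stay in $X$. If $\gamma\le0.15$, then
$X\sm\{v\}$ is a cluster, so $v$ has at least $0.3d$ more edges inside $X$ than
leaving $X$. This proves (b).

For (c), we may assume by \eqref{uncross} that $B\subseteq U$. We may also
assume that $\partial(B)<\varphi(y)$, so $B$ is a cluster. By Lemma~\ref{leaf},
neither $X\sm B$ nor $B\sm X$ is a cluster. With $y'=\|B\sm X\|$, inequality
\eqref{posi} gives $\partial(B)+\gamma\ge\varphi(y)+\varphi(y')$. In particular
$\varphi(y')<\theta$. Together with the choice of $X$, this yields
\[
 \partial(B)\ge\varphi(y)+\tfrac23y'-\gamma\qquad\text{and}\qquad
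 \partial(B)\ge\gamma+0.3y-0.3y'.
\]
Their sum gives $2\partial(B)\ge\varphi(y)+0.3y$, which implies the first
bound. Their combination with coefficients $9$ and $20$ gives
$29\partial(B)\ge9\varphi(y)+6y+11\gamma$, which implies the second.
\end{proof}

A vertex of $X$ may have only $d/2$ neighbours in $X$, so we must also use the
edges leaving $X$. We connect them through a random intermediate vertex, as in
Valiant's routing scheme \cite{Val}.

\begin{lemma}\label{hub}
Suppose that fractional demands are given between pairs of edges leaving $X$,
with total demand at most $\alpha$ at each edge. Then the demands can be routed
between the outer ends of these edges in $G-X$, with load at most $5\alpha$ on
every edge.
\end{lemma}

\begin{proof}
Let $S=V\sm X$ and $M=U\sm X$. For $B\subseteq S$ write $m(B)=e(X,B)$ and
$\partial_S(B)=e(B,S\sm B)$, so that $\partial(B)=m(B)+\partial_S(B)$. It
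suffices to find a random vertex $z\in S$ and a flow in $G[S]$ that carries one
unit from the outer end of each edge leaving $X$ to $z$, with expected load at
most $5$ on every edge.

For $Y\subseteq M$, comparing $X$ with $X\cup Y$ gives
$\partial_S(Y)\ge m(Y)-0.3\|Y\|$. Hence, for $A>1$,
\begin{equation}\label{slope}
 m(Y)>A\,\partial_S(Y)\quad\text{implies}\quad
 \partial(Y)<0.3\,\frac{A+1}{A-1}\,\|Y\|.
\end{equation}
If $B\subseteq S$ holds the anchor, then \eqref{uncross} can be rewritten as
\begin{equation}\label{hold}
 \partial_S(B)\ge m(S\sm B)-m(M\sm B)+\partial_S(M\sm B).
\end{equation}
Except in one easy case, we shall find a number $A$ and a set
$C\subseteq S\sm\{r\}$ such that
\begin{equation}\label{goal}
 m(S\sm B)\le A\,\partial_S(B)+\theta-\varphi(\|B\cap C\|)
 \qquad\text{for all }B\subseteq S.
\end{equation}
Since $m(S)<\theta$, a set $B$ satisfies \eqref{goal} whenever
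$m(B)+A\,\partial_S(B)\ge\varphi(\|B\cap C\|)$. Let $\bar d$ denote the average
of $\deg_C$ over $C$. Note that $\bar d\ge1-\partial(C)/\|C\|$.

\medskip\noindent
\emph{Case 1: $m(Y)\le4\partial_S(Y)$ for all $Y\subseteq M$.}
By \eqref{hold}, $m(S\sm B)\le4\partial_S(B)$ whenever $B$ holds the anchor. If
the anchor is the root, we take $z=r$ and are done by the max-flow min-cut
theorem. Otherwise let $C$ be the anchor and let $A=4$. Then $\bar d\ge2/3$. If
$B$ does not hold $C$, then $\partial(C\sm B)\ge\partial(C)$, so
\[
 \partial_S(B)\ge e(C\cap B,C\sm B)\ge\tfrac12\partial(C\cap B)
 \ge\tfrac12\varphi(\|B\cap C\|).
\]
Thus \eqref{goal} holds.

\medskip\noindent
\emph{Case 2: some $C\subseteq M$ has $m(C)>4\partial_S(C)$.}
By \eqref{slope}, $\bar d\ge1/2$. We verify \eqref{goal} with $A=3$. No subset
of $M$ is a cluster, by Lemma~\ref{leaf}. So
$\partial(U\cap B)\ge\varphi(\|B\cap C\|)$ for every $B\subseteq S$, and
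\eqref{uncross} settles the sets $B$ that do not hold the anchor.

Let $B$ hold the anchor and put $Y=M\sm B$. If $m(Y)\le3\partial_S(Y)$, we are
done by \eqref{hold}. Otherwise $\partial(Y)<0.6\|Y\|$ by \eqref{slope}. Then
$\|Y\|>1/3$, so $\partial(Y)\ge\theta$, and \eqref{hold} gives
$\partial_S(B)\ge\partial_S(Y)\ge\theta-m(Y)\ge m(B)$. By \eqref{uncross} and
Lemma~\ref{leaf},
\[
 m(B)+3\partial_S(B)\ge2\partial(B)\ge2\partial(U\sm B)
 \ge\partial(U)+\partial(U\sm B)\ge\partial(U\cap B).
\]
Again \eqref{goal} holds.

\medskip
In both cases let $C'=\{z\in C:\deg_C(z)\ge1/3\}$, $\Sigma=\deg_C(C')$ and
$c=\|C\|$. The linear function $y\mapsto c(y-\frac13)/(c-\frac13)$ is negative
on $[0,\frac13)$ and at most $y$ on $[\frac13,c]$. Evaluating it at $\deg_C(z)$
and summing over $z\in C$ gives
\[
 \Sigma\ge\frac{c^2}{c-1/3}\Bigl(\bar d-\frac13\Bigr)
 \ge\frac43\Bigl(\bar d-\frac13\Bigr).
\]
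So $\Sigma\ge4/9$ in Case 1 and $\Sigma\ge2/9$ in Case 2.

Choose $z\in C'$ with probability $\deg_C(z)/(\Sigma d)$. Give every edge of
$G[S]$ capacity $A$, and give each edge from $z$ to $C$ additional capacity
$\theta d/\deg_C(z)$. If $z\in B$ and $y=\|B\cap C\|<1/3$, then the additional
capacity leaving $B$ is at least $\theta(1-3y)d^2=(\theta-\varphi(y))d^2$. By
\eqref{goal}, the required flow to $z$ exists. The expected capacity of an edge
is at most $A+2\theta/\Sigma\le5$.
\end{proof}

Next we decide which vertices of $X$ to use, and what fraction $\sigma(uv)$ of
the demand of a pair $uv$ to send outside $X$. Put
$x(v)=\max\{0,1-\deg_X(v)\}$. At least $x(v)d$ edges at $v$ leave $X$, so
$x(X)\le\gamma<\theta$. Also $x(v)\le1/2$ by Lemma~\ref{profile}(b).

\begin{lemma}\label{count}
There are $p\le0.99$, a partition $X=W\cup Z$ with $3/5-1/d\le p\|W\|\le3/5$,
and numbers $\sigma(uv)\in[0,1]$ for the nonadjacent pairs $uv$ in $X$, such
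that the following holds. Put $\beta=(2-p)/(5p)$ and
$w(u)=\frac1d\sum_v\sigma(uv)$. Let $\Gamma=\frac2{d^2}\sum(1-\sigma(uv))$,
where the sum is over the nonadjacent pairs in $W$. Then
\begin{enumerate}
\item[\rm(a)] $w(u)\le\beta x(u)$ for all $u\in X$;
\item[\rm(b)] $\deg_X(u)+p\,w(u)\ge3/5$ for all $u\in W$;
\item[\rm(c)] $p^2\Gamma/2\le\theta(1-p)^2+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\in[0.6/n,\,0.99]$. Go through the nonadjacent pairs in a fixed order,
and give each the largest value in $[0,1]$ that keeps (a) valid. The resulting
$\sigma$ depends continuously on $p$. Give the edges of $G[X]$ weight $1$ and
the nonedges weight $\sigma$, and let $\delta(v)=\deg_X(v)+w(v)$ be the
weighted degree. Call sets $Z\subseteq P\subseteq X$ \DEF{admissible} if
\begin{itemize}
\item every pair in $P$ has weight $1$, $x>0$ on $P$, and $w=\beta x$ on
$X\sm P$;
\item $\deg_X+pw\le3/5$ on $Z$, and $\deg_X+pw\ge3/5$ on $W=X\sm Z$.
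\end{itemize}
The sets $P_p=\{v:w(v)<\beta x(v)\}$ and $Z_p=\{v:\deg_X(v)+pw(v)<3/5\}$ are
admissible. Here $Z_p\subseteq P_p$ because $p\beta\ge1/5$ and $x\le1/2$.

For admissible sets put $g=\|W\|$, $b=\|Z\|$, $Y=X\sm P$, $s=x(Y)$ and
$D=\Gamma-(g^2-g)$. In the rest of this proof we omit additive terms $O(1/d)$.
On $Z$ we have $w\le1/(10p)$ and $\delta\le3/5+(1-p)w$. Moreover,
$\Gamma=g^2-\delta(X)+2\delta(Z)-b^2$ and $\delta(X)\ge g+b-x(X)+w(X)$.
Therefore
\begin{equation}\label{D1}
 D\le x(X)-w(X)+b/5-b^2+2(1-p)w(Z).
\end{equation}
Since $w(X)\ge\beta s+w(Z)$, it follows that
\begin{equation}\label{D2}
 D\le\theta-\beta s+b/5-b^2\le\theta-\beta s+0.01\qquad\text{if }p\ge1/2.
\end{equation}

\medskip\noindent
\emph{Choice of $p$.}
We claim that $g>0.61$ when $p=0.99$. Since $\Gamma\ge0$, we have
$g(1-g)\le D$, so \eqref{D2} excludes $0.39\le g\le0.61$. If $g<0.39$, then
$b\ge2/3-g>0.27$, and \eqref{D2} gives
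$D-g(1-g)\le-\frac2{15}(\frac23-g)$, a contradiction.

Let $p$ be the least value with $p\|X\sm Z_p\|\ge3/5$. It exists by the claim
and by continuity. If $p=0.6/n$, take $P=P_p$ and $Z=Z_p=\emptyset$. Otherwise
take an increasing sequence $p_i\to p$ along which $P_{p_i}=P$ and
$Z_{p_i}=Z'$ are constant. Then $Z_p\subseteq Z'$ and $p\|X\sm Z'\|\le3/5$. By
continuity, $Z$ and $P$ are admissible for $p$ whenever
$Z_p\subseteq Z\subseteq Z'$. Choose such a set $Z$ with
$3/5-1/d\le pg\le3/5$.

It remains to prove (c). Put $\xi=0.6(1-p)/p$. Then $g=3/5+\xi$ and
$\beta=1/5+2\xi/3$, and (c) says that $\Gamma\le\frac{100}{81}\xi^2$.
Equivalently,
\[
 D\le\Phi:=\tfrac{19}{81}\xi^2-\tfrac15\xi+\tfrac6{25}.
\]

\medskip\noindent
\emph{Case 1: $p\le1/3$.}
On $Z$ we have $\deg_X\le3/5\le\frac32x$. Hence
$D\le g-2e(W)\le x(W)+\deg_X(Z)\le\frac32\theta=\frac13$. As $\xi\ge6/5$, we
have $\Phi>1/3$.

\medskip\noindent
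\emph{Case 2: $p>1/3$ and $n>1$.}
Here $\beta<1$. Let $k=\|P\|$. Counting the edges from $P$ to $X$ and from $P$
to $V\sm X$ gives
\[
 x(P)\le k(1-k)+w(P)-e(P,Y)\qquad\text{and}\qquad
 x(P)\le\gamma-\partial(Y)+e(P,Y).
\]
If $\|Y\|\ge1/3$, then $\partial(Y)\ge\gamma$ by Lemma~\ref{profile}(a).
Otherwise $k>1-\|Y\|>2/3$, so $\partial(Y)\ge k(1-k)$. In both cases, adding
the two inequalities gives $x(P)\le1/8+w(P)/2$. Substitute
$x(X)-w(X)=(1-\beta)x(X)+\beta x(P)-w(P)$ into \eqref{D1}, and use
$w(P)\ge w(Z)$. We obtain
\[
 D\le\theta-\tfrac7{72}\beta+b/5-b^2+(1-2p+\beta/2)w(Z).
\]
Since $0\le w(Z)\le b/(10p)$ and $(1+\beta/2)/(10p)\le g/4$, the last three
terms sum to at most $\max\{b/5,gb/4\}-b^2\le\max\{1/100,g^2/64\}$. On the
other hand,
\[
 \Phi-\theta+\tfrac7{72}\beta=\tfrac{19}{81}\xi^2-\tfrac{73}{540}\xi
 +\tfrac{67}{1800}.
\]
This quadratic is always larger than $0.017$. It also exceeds $g^2/64$ by at
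least $0.218\xi^2-0.154\xi+0.031$, which is positive.

\medskip\noindent
\emph{Case 3: $n\le1$.}
Here $p\ge3/5$. If $s\ge5\xi/12$, then \eqref{D2} gives
\[
 \Phi-D\ge\tfrac{83}{162}\xi^2-\tfrac7{60}\xi+\tfrac7{900}>0.
\]
Suppose that $s<5\xi/12$. Let $h(v)=n-\delta(v)$ be the weight missing at $v$.
Every pair of weight less than $1$ meets $Y$, so $\Gamma/2\le h(Y)-h(Z)$. Using
$n\le1$ and $x\le1/2$, on $Y$ we have
\[
 h\le n-1+(1-\beta)x\le(2n-1-\beta)x=(4\xi/3+2b)x.
\]
On $Z$ we have $h\ge n-3/5-(1-p)/(10p)=5\xi/6+b$. Therefore
\[
 \Gamma/2\le s(4\xi/3+2b)-b(5\xi/6+b)\le\tfrac59\xi^2,
\]
and so $\Gamma\le\frac{10}9\xi^2\le\frac{100}{81}\xi^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dense}]
Suppose first that $G$ has a cluster and that $\gamma>0.15$. Take $p$, $W$, $Z$
and $\sigma$ from Lemma~\ref{count}.

For each nonadjacent pair $uv$ in $X$, reserve a flow of value $p^2\sigma(uv)$
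from $u$ to $v$ through $G-X$, spread evenly over the edges that leave $X$ at
$u$ and at $v$. By Lemma~\ref{count}(a), each such edge carries at most
$p^2\beta\le p$. By Lemma~\ref{hub}, these flows can be chosen with load at
most $5p^2\beta=1-(1-p)^2$ on every edge not inside $X$. So every edge $e$
still has capacity at least $(1-p)^2\kappa(e)$ as an inner edge, where
$\kappa(e)=1/(1-p)$ if $e$ lies inside $X$ and meets $Z$, and $\kappa(e)=1$
otherwise.

For $u\in W$ define a function $c_u$ on $X$. It equals $1-p$ at the neighbours
of $u$ in $W$, it equals $1$ at the neighbours of $u$ in $Z$, it equals
$p\,\sigma(us)$ at each non-neighbour $s\in Z$, and it is zero elsewhere. Walks
from $u$ of total weight $p\,c_u(s)$ can reach $s$, either by the edge $us$ or
by the reserved flow. A nonadjacent pair $uv$ in $W$ still needs weight
$p^2(1-\sigma(uv))$. So the total weight still needed at $u$ is at most
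\[
 pd\Bigl(\frac35-p\deg_W(u)-\frac pd\sum_{v\in W}\sigma(uv)\Bigr)
 \le pd\,c_u(X),
\]
by Lemma~\ref{count}(b). Let $\mu_u$ be the probability distribution
proportional to $c_u$. We may therefore start each remaining demand at $u$ by
spreading it according to $\mu_u$.

We claim that for every $B\subseteq V$, the edges leaving $B$ have total
$\kappa$-capacity at least $\theta|\mu_u(B)-\mu_v(B)|d^2$. Let $Y$ be the
smaller of $X\cap B$ and $X\sm B$, and let $y=\|Y\|$. It suffices to bound this
capacity below by $\theta\mu_u(Y)d^2$ for every $u\in W$. If $y\ge1/2$, this
follows from Lemma~\ref{profile}(c). Otherwise put
$\zeta=\frac p{1-p}\|Y\cap Z\|$. Since $\deg_X(u)\ge1/2$,
\[
 \theta\mu_u(Y)\le\theta\,\frac{y+\zeta}{1/2+\zeta}
 \le\frac49y+\frac89\zeta\Bigl(\frac12-y\Bigr).
\]
Each vertex of $Y\cap Z$ has at least $(1/2-y)d$ neighbours in $X\sm Y$. So by
Lemma~\ref{profile}(c) the capacity is at least
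$\bigl(\frac49y+\zeta(\frac12-y)\bigr)d^2$, which proves the claim.

By the max-flow min-cut theorem, there is a unit flow from $\mu_u$ to $\mu_v$
with load at most $\kappa(e)/(\theta d^2)$ on every edge $e$. Use it for the
remaining demand of $uv$. These demands sum to $p^2\Gamma d^2/2$. By
Lemma~\ref{count}(c), after scaling them by $1-o(1)$ we put load at most
$(1-p)^2\kappa(e)$ on $e$. This is the required routing.

\medskip
In the two remaining cases nothing is reserved. We take $\kappa=1$ and
$p=0.6/\|W\|$, and we let $c_u$ equal $1-p$ at all neighbours of $u$ in $X$ and
zero elsewhere. We will have $\deg_X\ge0.65$ on $W$, so that
$\mu_u(Y)\le\min\{1,\|Y\|/0.65\}$. The preceding argument then applies with
$0.2$ in place of $\theta$.

If $G$ has a cluster and $\gamma\le0.15$, let $W=X$. The weight needed at $u$
is at most $pd(0.6-p\deg_X(u))\le pd\,c_u(X)$. The cut condition is the first
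bound in Lemma~\ref{profile}(c). The total demand, divided by $d^2$, is at most
\[
 \tfrac12p^2(n^2-n+0.15)=0.2(1-p)^2-\tfrac12(0.2-0.5p)^2\le0.2(1-p)^2.
\]

If $G$ has no cluster, let $X=V_0$ and $W=\{u\in X:\deg_X(u)\ge0.65\}$. By
\eqref{big}, $\|W\|\ge12$, so $p\le0.05$. The weight needed at $u$ is at most
$0.6pd\le pd\,c_u(X)$. The cut condition holds because
$\partial(B)\ge\varphi(\|B\|)$ for all $B\subseteq V_0$. The total demand,
divided by $d^2$, is at most $0.18\le0.2(1-p)^2$.
\end{proof}

\section{Reduction to dense graphs}\label{sect:red}

In this section we prove Lemma~\ref{reduce}. We use sets that expand at a
sublinear rate, an idea due to Koml\'os and Szemer\'edi \cite{KS}. We may
assume that $1/\eps$ is a large power of two. Choose constants
$\eps\gg\lambda\gg a\gg\eta>0$, each sufficiently small in terms of the
previous ones, and put
\[
 K=(24/\eps)^{1/a},\qquad \psi(y)=\min\{y/4,\ \eps y^a+\eta y^{2/3}\}.
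\]
The function $\psi$ is increasing and concave, with $\psi(K)\le25$ and
$\psi(\lambda^2K/2)\ge15$. Moreover, $y\psi'(y)/\psi(y)$ is at most $2/3$ for
$y\ge1$, and at most $2a$ for $1\le y\le K$.

\begin{lemma}\label{link}
Let $H$ have maximum degree at most $2d$, let $n=\|V(H)\|\ge\lambda^{-3}$, and
put $n_1=\min\{n,K\}$. Suppose that $\partial_H(Y)\ge\psi(\|Y\|)/12$ whenever
$\|Y\|\le n/2$. Let a list of pairs of vertices be given, and let $m(Y)d^2$ be
the number of their ends in $Y$, counted with multiplicity. Suppose that
$m(V(H))\le25$ and
\begin{equation}\label{linkcond}
 m(V(H)\sm B)\le(1+\eps)\partial_H(B)\qquad\text{whenever }
 \|B\|\ge\lambda^2n_1.
\end{equation}
Then all but $O(\eps)d^2$ of the pairs can be joined by edge-disjoint paths.
\end{lemma}

\begin{proof}
Note that $H$ has minimum degree at least $d/48$. By Lemma~\ref{split}(b), it
has a spanning subgraph $R$ containing a fraction between $\eps/2$ and $2\eps$
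of every edge-cut. Let $H'=H-E(R)$. We find many small clique immersions in
$R$, and then use $H'$ to send both ends of each pair to one of them.

\bigskip\noindent
(1) $R$ contains an immersion of a graph $R^*$ with $O(d)$ vertices, maximum
degree at most $2d$, and at least $\eps n_1d^2/200$ edges.

\smallskip
Let $L$ be a constant that is large in terms of $\eta$. If $n$ is bounded in
terms of $L$, take $R^*=R$. Otherwise let $k$ be a power of two between
$\eps d\psi(L)/(400L)$ and twice that number. Apply Lemma~\ref{split}(b) to
split $R$ into two parts, and again to split one of them into $k$ parts. We
obtain a subgraph $R_0$ of minimum degree at least $\eps d/384$, and subgraphs
$R_1,\dots,R_k$, each containing a fraction at least $\eps/(16k)$ of every
edge-cut of $H$. By concavity of $\psi$, for $i\ge1$ at least $\min\{|Y|,Ld\}$
edges of $R_i$ leave $Y$ whenever $\|Y\|\le n/2$. By Menger's theorem, any two
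disjoint sets of the same size, at most $Ld$, can be matched by edge-disjoint
paths in $R_i$.

Let $s=\lfloor\eps d/1000\rfloor$, and fix a set $I$ whose size is a multiple
of $s$ between $Ld/2$ and $Ld$. For $i=1,\dots,k$, choose $|I|/s$
vertex-disjoint stars in $R_0$ with $s$ leaves each, avoiding $I$ and all
earlier centres. This can be done greedily, since only $O(Ld/\eps)$ vertices
are forbidden at any time and $n$ is large. Match the leaves of these stars to
$I$ by paths in $R_i$. Altogether we obtain an immersion of a simple bipartite
graph between $I$ and the centres. It has
$k|I|\ge\eps\psi(L)d^2/800\ge Kd^2$ edges, which proves (1).

\bigskip
Apply Theorem~\ref{oneimm} repeatedly until half of the edges of $R^*$ are
used. This gives $J=O(1)$ edge-disjoint immersions of $K_h$ in $R$, where
$h=\Theta(d)$ and $Jh^2\ge\eps n_1d^2/400$. Let $A_1,\dots,A_J$ be their sets
of branch vertices. A \DEF{port} is a pair $(j,z)$ with $z\in A_j$. Let $\pi$
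be the distribution of $z$ for a uniformly random port. Each vertex lies in at
most $2d/(h-1)$ of the sets $A_j$, so $\pi(z)\le1/(\lambda n_1d)$. In
particular, $\pi(B)\ge\lambda$ implies $\|B\|\ge\lambda^2n_1$.

\bigskip\noindent
(2) There is a probability distribution $\omega\le1/(\lambda Jh)$ on the ports
such that $\omega(j,z)$ units of flow can be sent in $H'$ from every end to
$z$, for all ports $(j,z)$ simultaneously, with total load at most $1+54\eps$
on each edge.

\smallskip
We use duality and ball growing, as in \cite{LR}. Give the edges of $H'$
nonnegative lengths with sum $d^2$. By the minimax theorem, it suffices to find
a set of $\pi$-measure at least $\lambda$ in which every vertex has total
distance at most $(1+54\eps)d^2$ to the ends. Let $B(z,\rho)$ be the ball with
centre $z$ and radius $\rho$.

Suppose that every ball of radius $\eps$ has $\pi$-measure less than $\lambda$,
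and choose $z$ according to $\pi$. An edge contributes to
$\int_0^\eps\partial_{H'}(B(z,\rho))\,d\rho$ only if $z$ is within distance
$\eps$ of one of its ends. So this integral has expectation at most $2\lambda$.
On the other hand, the expected total length of the edges at $z$ is at most
$2d/(\lambda n_1)\le2\lambda^2d$. Hence $\|B(z,\eps/2)\|\ge1/100$ with
probability at least $1/2$. The complement of $B(z,\eps)$ has size at least
$\lambda^2n_1\ge1$. So with probability at least $1/2$ the integrand is at
least $\psi(1/100)/13\ge\eps/1300$ throughout $[\eps/2,\eps]$. This is a
contradiction, since $\lambda$ is much smaller than $\eps^2$.

Thus some ball $B(z_0,\eps)$ has $\pi$-measure at least $\lambda$. By
\eqref{linkcond}, the total distance from $z_0$ to the ends, divided by $d^2$,
is
\[
 \int_0^\infty m\bigl(V(H)\sm B(z_0,\rho)\bigr)\,d\rho
 \le25\eps+\frac{1+\eps}{1-2\eps}.
\]
For other vertices of this ball it is larger by at most $25\eps$. This proves
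(2).

\bigskip
Multiply the flows in (2) by $1-55\eps$, and let $F_j$ be the sum of those
going to the ports $(j,z)$ with $z\in A_j$. Then $F_j$ takes the same amount
$q_j$ from every end, where $\sum_jq_j=1-55\eps$. It delivers at most
$25d^2/(\lambda Jh)\le h/40$ to each vertex of $A_j$. The total load on each
edge is at most $1-\eps$.

Fix a power of two $k'\ge2J/\eps$. Round the load of each $F_j$ on each edge up
to a multiple of $1/k'$, and add $1/k'$. Group the edges according to the
resulting vectors, and split each of the $O(1)$ groups into $k'$ parts by
Lemma~\ref{split}(a). Distribute the parts as the vectors prescribe. This gives
edge-disjoint subgraphs $H_1,\dots,H_J$ of $H'$ such that, for every $Y$, the
number of edges of $H_j$ leaving $Y$ exceeds the load of $F_j$ on this cut by
at least $\partial_{H'}(Y)d^2/(2k')$.

Independently assign each pair to the index $j$ with probability $q_j$,
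discarding it with probability $55\eps$. Let $m_j(Y)d^2$ be the number of ends
in $Y$ of pairs assigned to $j$. We claim that with high probability
\[
 m_j(Y)\le\partial_{H_j}(Y)+\lfloor h/20\rfloor\,|A_j\cap Y|/d^2+o(1)
 \qquad\text{for all $j$ and $Y$}.
\]
This is trivial if $\partial_{H'}(Y)\ge50k'$. Otherwise $Y$ or its complement
has $O(d)$ vertices. Such sets divide the ends in only $\exp(O(d\log d))$ ways.
By Hoeffding's inequality, $m_j(Y)=q_jm(Y)+o(1)$ for all of them, and the claim
follows from the existence of $F_j$.

By the max-flow min-cut theorem, all but $o(d^2)$ of the ends assigned to $j$
can be joined to $A_j$ by edge-disjoint paths in $H_j$, with at most $h/20$
paths ending at each vertex. It remains to join at most $h^2/40$ pairs inside
the immersed $K_h$. We do so greedily by paths of length two, using no vertex
as the middle vertex more than $\lceil h/10\rceil$ times. At most $h/4+2$ edges
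are ever used at a vertex, and at most $h/4$ middle vertices become exhausted.
So a suitable middle vertex is always available.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reduce}]
A \DEF{core} is an inclusion-minimal nonempty set $Q$ with
$\partial(Q)\le\psi(\|Q\|)$. Cores exist because $\partial(V(G))=0$. Let $Q$ be
a core and let $n=\|Q\|$. Then $n\ge3/4$. If $n<\lambda^{-3}$, then
$\partial(Q)\le2\eps$, and (ii) holds trivially for the cluster $V_0=Q$. So we
may assume that every core has size at least $\lambda^{-3}$.

Let $Y\subseteq Q$ with $0<y=\|Y\|\le n/2$. By the minimality of $Q$ and the
concavity of $\psi$,
\begin{equation}\label{core}
 2e(Y,Q\sm Y)=\partial(Y)+\partial(Q\sm Y)-\partial(Q)
 \ge\partial(Y)-y\psi'(n/2)\ge(1-\tau)\partial(Y),
\end{equation}
where $\tau=2/3$ in general and $\tau=2a$ if $n\le K$. In particular,
$e(Y,Q\sm Y)\ge\psi(y)/6$.

\medskip\noindent
\emph{Case 1: some core $Q$ has size $n>K$.}
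At least half of the vertices of $Q$ have $\deg_Q\ge0.9$. Choose a random set
$T$ of $\lfloor3d/5\rfloor$ of these. A given vertex has more than
$d/(\lambda^2K)$ neighbours in $T$ with probability at most
$(7\lambda^2K/n)^{d/(\lambda^2K)}$, which is less than $1/(nd)$. So we may
assume that no vertex of $Q$ does. Then
\[
 e(T,Y)\le\min\{\|Y\|/(\lambda^2K),\,1.2\}\le\psi(\|Y\|)/12
 \qquad\text{for all }Y\subseteq Q\sm T.
\]
Hence $H=G[Q\sm T]$ has the expansion required in Lemma~\ref{link}. For each
pair $u,v\in T$ choose an edge from $u$ to $H$ and an edge from $v$ to $H$,
using no edge twice, and list the pair of their ends in $H$. Condition
\eqref{linkcond} follows from the last display if $B$ contains at least half of
$V(H)$. Otherwise it follows from $\psi(\lambda^2K/2)\ge15$. Now
Lemma~\ref{link} gives (i).

\medskip\noindent
\emph{Case 2: every core has size at most $K$.}
Then every core $Q$ has $\partial(Q)\le25$. For $Y\subseteq Q$ put
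$m_Q(Y)=e(Y,V(G)\sm Q)$. By \eqref{core},
\begin{equation}\label{linked}
 m_Q(Y)\le(1+\eps)\,e(Y,Q\sm Y)\qquad\text{if }\|Y\|\le n/2.
\end{equation}
Let $B\subseteq Q$ with $\lambda^2n\le\|B\|\le n/2$. Then
$\partial(B)\ge\lambda^{4a}\psi(n)\ge(1-\eps/4)\partial(Q)$, and so
$e(B,Q\sm B)\ge\partial(Q)/4$ by \eqref{core}. It follows that
\[
 m_Q(Q\sm B)=\partial(Q)-\partial(B)+e(B,Q\sm B)\le(1+\eps)\,e(B,Q\sm B).
\]
Thus Lemma~\ref{link} applies to $G[Q]$ and the inner ends of any disjoint
pairs of edges leaving $Q$.

Take a maximal family of disjoint cores. If it has only one member $Q_1$, let
$V_0=V(G)$. Otherwise identify each member to a single vertex. Among all sides
of minimum cuts between two of these vertices, let $V_0$ be inclusion-minimal.
Say that it is a side of a minimum cut between $Q_1\subseteq V_0$ and $Q_2$. If
$V_0$ contained another member $Q_3$, then by the uncrossing lemma of Gomory
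and Hu \cite{GH} some minimum cut between $Q_1$ and $Q_3$ would have a side
properly contained in $V_0$.

So in either case $V_0\sm Q_1$ contains no core, and
$\partial(V_0)\le\partial(Q_1)\le25$. Hence
$\psi(\|V_0\sm Q_1\|)\le\partial(V_0\sm Q_1)\le50$, which bounds $\|V_0\|$ by a
constant $K_0$. Also $\|V_0\|\ge\lambda^{-3}$, so \eqref{big} holds. If
$V_0=V(G)$, we are done.

Otherwise, by Menger's theorem, the edges leaving $V_0$ extend to edge-disjoint
paths to $Q_2$ that stay outside $V_0$ in the identified graph. Give each path
weight $1/(1+\eps)$. By \eqref{linked}, the flow that enters any other member
of the family can be carried within that member to the edges by which it
leaves. By the integrality of maximum flows, all but $25\eps d^2$ of the edges
leaving $V_0$ therefore extend to edge-disjoint paths of $G$ that stay outside
$V_0$ and stop on first reaching $Q_2$. Given disjoint pairs of edges leaving
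$V_0$, follow these paths and apply Lemma~\ref{link} in $G[Q_2]$. This proves
(ii).
\end{proof}

\end{document}
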